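\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathbf O}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathfrak i}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Smoothing effect of rough differential equations\\ without Malliavin calculus}
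\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Kusuoka--Stroock derivative bounds and H\"ormander's theorem for rough differential equations under two assumptions on the noise: it has moments of the right order, and its increments over well separated intervals are conditionally independent with nondegenerate covariance. No Gaussian, Markov or differentiable structure is required, and the Jacobian of the flow need not be integrable. The results apply to fractional Brownian motion with $H>1/4$, to long memory noises built from coin tosses or Poisson points, to imaginary multiplicative chaos and to Hermite processes.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the law of the solution to
\begin{equation}\label{sde}
X^x_t=x+\int_0^tV_0(X^x_s)\,ds+\sum_{i=1}^d\int_0^tV_i(X^x_s)\,dZ^i_s ,
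\end{equation}
where $V_0,\dots,V_d$ are $C_b^\infty$ vector fields on $\R^n$ and $Z$ is a random rough path whose increments over a time $\tau$ have size $\tau^H$, with $H\in(0,1)$. For a word $I=(i_1,\dots,i_k)$ in the letters $0,\dots,d$, put $V_{[I]}=[\cdots[V_{i_1},V_{i_2}],\dots,V_{i_k}]$. Its weight $\|I\|$ is obtained by counting $1$ for each zero and $H$ for each other letter. We write $\A_1$ for the set of nonempty words other than $(0)$.

When $Z$ is a Brownian motion, H\"ormander's bracket condition implies that $X_t^x$ has a smooth density. This was extended to fractional Brownian motion with $H>1/2$ in \cite{BH}. For rougher Gaussian noises, existence of the density was proved in \cite{CF}, and smoothness in \cite{HP,CHLT} with the help of the moment bounds on the Jacobian found in \cite{CLL}. A quantitative form of these results concerns the operator
\[
P_tf(x)=\E f(X_t^x).
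\]
It goes back to Kusuoka and Stroock \cite{KS}, and only requires that the brackets be finitely generated, which is Kusuoka's UFG condition (Assumption \ref{UFG}).

\begin{theorem}[Kusuoka \cite{Ku} for $H=1/2$; Baudoin, Ouyang and Zhang \cite{BOZ}]\label{old}
Let $Z$ be a fractional Brownian motion with $H>1/4$, let $V_0=0$ and assume UFG. For each $x$ and $I_1,\dots,I_k\in\A_1$,
\[
|V_{[I_1]}\cdots V_{[I_k]}P_tf(x)|\le Ct^{-\|I_1\|-\dots-\|I_k\|}\|f\|_\infty,\qquad t\in(0,1],\ f\in C_b^\infty .
\]
\end{theorem}

The proof in \cite{BOZ} dispenses with martingales and the Markov property. Like those of the other results above, it still differentiates the solution with respect to a Gaussian noise. Much less is known for continuous drivers that are neither Gaussian nor semimartingales. Chevyrev and Ogrodnik \cite{CO} obtain existence of a density for Markovian rough paths. Loosveldt, Nachit and Nourdin \cite{LNN} obtain it for elliptic equations driven by processes in a Wiener chaos. For several such noises, smoothness of the law of the noise itself is recent \cite{AJJ,LNNT,Mo}.

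Our purpose is to show that the smoothing effect does not depend on any differential calculus on the probability space. We make two assumptions. The iterated integrals of $Z$ have moments of the natural order (Assumption \ref{mom}). Given a suitable $\sigma$-field, which contains the noise outside a family of well separated intervals, the increments over these intervals are independent and have nondegenerate covariance (Assumption \ref{ind}). Neither assumption asks any random variable to have a density.

\begin{theorem}[General noise]\label{main}
Let $Z$ satisfy Assumptions \ref{mom} and \ref{ind}, and assume UFG on $\R^n$. For $k,k'\ge0$ and $I_1,\dots,I_k,J_1,\dots,J_{k'}\in\A_1$ there is a constant $C$ such that
\[
\big\|V_{[I_1]}\cdots V_{[I_k]}P_t\big(V_{[J_1]}\cdots V_{[J_{k'}]}f\big)\big\|_\infty\le Ct^{-\sum\|I_j\|-\sum\|J_j\|}\|f\|_\infty
\]
for all $t\in(0,1]$ and $f\in C_b^\infty$.
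\end{theorem}

Derivatives of $P_tf$ are taken along the flows of the vector fields, and their existence is part of the statement. A local version of the theorem yields H\"ormander's theorem, with estimates.

\begin{theorem}\label{hor}
Let $Z$ satisfy Assumptions \ref{mom} and \ref{ind}, and let $t\in(0,1]$. Let $\mathcal H$ be the open set on which the $V_{[I]}$, $I\in\A_1$, span $\R^n$.
\begin{enumerate}
\item If $f$ is bounded and Borel, $P_tf$ is smooth on $\mathcal H$. If $x\in\mathcal H$, the law of $X_t^x$ is absolutely continuous.
\item For every $x\in\R^n$, the law of $X^x_t$ has a smooth density $p_t(x,\cdot)$ on $\mathcal H$, and $p_t$ is smooth on $\mathcal H\times\mathcal H$.
\item Suppose that $\sum_{I\in\A_1,\|I\|\le l}\langle V_{[I]}(y),\eta\rangle^2\ge c|\eta|^2$ for some $l,c>0$ and all $y,\eta$. Put
\[
v_t(y)=\max\big\{t^{\|K_1\|+\dots+\|K_n\|}|\det(V_{[K_1]},\dots,V_{[K_n]})(y)|:\ K_j\in\A_1,\ \|K_j\|\le l\big\}.
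\]
Then for every $\nu>0$, uniformly in $t,x,y$,
\[
\big|V^x_{[I_1]}\cdots V^x_{[I_k]}V^y_{[J_1]}\cdots V^y_{[J_{k'}]}p_t(x,y)\big|\le\frac{Ct^{-\sum\|I_j\|-\sum\|J_j\|}}{v_t(y)}\Big(1+\frac{|x-y|}{t^H}\Big)^{-\nu}.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{main} contains Theorem \ref{old}, and the exponents are the same for every noise in the class. Without drift, $v_t(y)$ is comparable for small $t$ to the volume of the sub-Riemannian ball of radius $t^H$ \cite{NSW}. The bound on $p_t$ thus has the order of the lower bound proved for fractional Brownian motion in \cite{GOT}.

A typical new example is
\begin{equation}\label{coins}
Z^i_t=\sum_{S\subset[0,1]\text{ dyadic}}\epsilon^i_S\,|S|^{H-1}\,|S\cap[0,t]|,\qquad H\in(1/2,1),
\end{equation}
where the $\epsilon_S^i$ are independent signs. Others are fractional Poisson motion and imaginary multiplicative chaos. We know of no earlier smoothness result for nonlinear equations driven by these three noises. Hermite processes also satisfy the assumptions. We do not recover the refinement in \cite{BOZ} where $\|f\|_\infty$ is replaced by an $L^p$ norm, and we do not claim to cover every noise considered in \cite{CHLT,CO,LNN}.

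The proof has two parts. We first show that the truncated signature has a smooth conditional law. For each frequency we select many intervals, so short that the phase is almost linear in the corresponding increments. Each interval then reduces the characteristic function slightly. The nonlinear part of the phase is removed by a Taylor expansion, as in the theory of $U$-statistics \cite{BGZ}; see \cite{DH} for a different Fourier analysis of random products in nilpotent groups. We then transfer the result to \eqref{sde}, by replacing the flow on a short initial or final interval by a function of the signature. Approximation by the signature is used in \cite{KS,GOT} and is related to the lifting of \cite{RS}. Balancing an approximation error against the cost of integrating by parts is the method of \cite{FP,DR,BC}. The point here is that the cost does not depend on the truncation level, while the error is an arbitrarily small change of parameters. The rest of the flow is treated as a bounded test function, so its Jacobian is never estimated.

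Section 2 contains the assumptions and the background on rough paths. Section 3 proves the estimates on the signature, and Section 4 the integration by parts formula. The theorems are deduced in Section 5, and the examples are checked in Section 6.

\section{Differential equations driven by random rough paths}

\subsection{Words and Lie series}

We write $|I|$ for the length of a word and $I*J$ for concatenation. We put $H_0=1$, $H_i=H$ for $i\ge1$, and $\A_1(l)=\{I\in\A_1:\|I\|\le l\}$. In the algebra of formal series in noncommuting variables $e_0,\dots,e_d$, let $e_I=e_{i_1}\cdots e_{i_k}$, let $e_{[I]}$ be the iterated bracket, and let $\Delta_\tau$ be the automorphism $e_I\mapsto\tau^{\|I\|}e_I$. For a Lie polynomial $A$, the vector field $V_A$ is defined by linearity from $V_{e_{[I]}}=V_{[I]}$.

Let $\g_N$ be the space of Lie polynomials of degree at most $N$, with the bracket truncated at degree $N$. Let $\ii_N\subset\g_N$ be the hyperplane spanned by the $e_{[I]}$, $I\in\A_1$. It is the ideal generated by $e_1,\dots,e_d$. For $A\in\g_N$, the operator $T_A=\int_0^1e^{u\ad_A}du$ is unipotent and preserves $\ii_N$. The right and left invariant vector fields
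\[
R_E(A)=\partial_\epsilon\log(e^{\epsilon E}e^A)\big|_{\epsilon=0}=T_A^{-1}E,\qquad
L_E(A)=\partial_\epsilon\log(e^Ae^{\epsilon E})\big|_{\epsilon=0}=T_A^{-1}e^{\ad_A}E
\]
are polynomial in $A$, of degree at most $N$.

\subsection{The driving noise}

A random rough path is a random continuous family $\Z_{s,t}=\sum_IZ^I_{s,t}e_I$, $0\le s\le t\le1$, of exponentials of Lie series, such that $\Z_{s,u}\Z_{u,t}=\Z_{s,t}$ and $Z^0_{s,t}=t-s$. The $Z^I_{s,t}$ are the iterated integrals of $(t,Z_t)$. For $Q=[s,t]$ we write $\Z_Q=\Z_{s,t}$ and $Z_Q=(Z_Q^1,\dots,Z_Q^d)$. Once a truncation level $N$ is chosen, we put
\[
\Lambda_Q=\log\Z_Q\in\g_N,\qquad\hat\Lambda_Q=\Delta_{t-s}^{-1}\Lambda_Q\in e_0+\ii_N .
\]
The $\sigma$-field $\F_Q$ is generated by the $\Z_{u,v}$ with $(u,v)\cap Q=\emptyset$.

\begin{assumption}\label{mom}
For every word $I$ and $p\ge1$, $\ \|Z^I_{s,t}\|_{L^p}\le C_{I,p}|t-s|^{\|I\|}$.
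\end{assumption}

\begin{assumption}\label{ind}
There are constants $\theta\ge0$ and $C_p$ with the following property. Let $Q_1,\dots,Q_m\subset[0,1]$ be intervals of a common length $\tau$, at mutual distances at least $m^\theta\tau$. Then there is a $\sigma$-field $\G$, possibly on an enlarged probability space, such that:
\begin{enumerate}
\item $\Z_{s,t}$ is $\G$-measurable whenever $(s,t)$ meets no $Q_j$;
\item $\Z_{Q_1},\dots,\Z_{Q_m}$ are conditionally independent given $\G$;
\item the matrices $\Sigma_j=\operatorname{Cov}(\tau^{-H}Z_{Q_j}\mid\G)$ satisfy $\E(\det\Sigma_j)^{-p}\le C_p$ for all $p\ge1$.
\end{enumerate}
\end{assumption}

Both assumptions are inherited, with the same constants, by the rescaled path
\begin{equation}\label{scale}
(u,v)\mapsto\Delta_\tau^{-1}\Z_{s+\tau u,s+\tau v}.
\end{equation}

\begin{remark}
Conditions 1 and 3 form a two-sided local nondeterminism property, similar to the one used for Gaussian processes in \cite{CHLT}. They do not suffice. Give Wiener measure the density $g(Z_1)$, where $1/2\le g\le2$ is Borel. Assumption \ref{mom} and conditions 1 and 3 still hold, with $\G$ generated by the increments outside the $Q_j$, but the density of $Z_1$ need not be continuous.
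\end{remark}

\subsection{The equation}

Fix $\gamma\in(H/2,H)$. By Kolmogorov's criterion, $\Z$ is a weakly geometric $\gamma$-H\"older rough path, and its homogeneous H\"older norm has all moments. Let $[\Z]_Q$ be its homogeneous $1/\gamma$-variation norm on $Q$. We use the following facts from \cite[Chapters 9--11]{FV}, where $k$ is a large integer depending on $\gamma$.
\begin{itemize}
\item Equation \eqref{sde} generates a flow of smooth diffeomorphisms $\Phi_Q=\Phi_{s,t}$, and $\Phi_Q$ is determined by the increments of $\Z$ inside $Q$. One has $|\Phi_Qz-z|\le C\max(w,w^{1/\gamma})$ with $w=[\Z]_Q\max_i\|V_i\|_{C_b^k}$.
\item Solutions are limits of solutions driven by smooth paths. Hence a smooth map that carries one system of vector fields to another carries solutions to solutions. The path $u\mapsto\Lambda_{[s,u]}$ solves the equation with vector fields $L_{e_i}$, and stays in a fixed bounded set if $[\Z]_Q\le1$.
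\item If $[\Z]_Q\le1$, the solution is a locally Lipschitz function of the vector fields, from $C_b^k$ to the uniform norm, with constants independent of the driver.
\end{itemize}

\begin{assumption}[UFG on an open set $\mathcal D$]\label{UFG}
There are $l>0$ and functions $\omega_I^J\in C_b^\infty(\R^n)$ such that, for every $I\in\A_1$,
\[
V_{[I]}=\sum_{J\in\A_1(l)}\omega_I^JV_{[J]}\quad\text{on }\mathcal D.
\]
\end{assumption}

This holds on a neighborhood of any compact subset of $\mathcal H$. Under the hypothesis of Theorem \ref{hor}(3) it holds on $\R^n$.

\section{Basic estimates}

From now on Assumptions \ref{mom} and \ref{ind} are in force. The constants of this section depend on the noise only through the constants in these assumptions. The main result is the following.

\begin{theorem}\label{fourier}
For all $N,\nu\ge1$ there is $C$ such that, for every interval $Q$ and every $\xi\in\ii_N^*$,
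\[
\E\Big|\E\big[e^{i\xi(\hat\Lambda_Q-e_0)}\mid\F_Q\big]\Big|\le C(1+|\xi|)^{-\nu}.
\]
Consequently, given $\F_Q$, the variable $\hat\Lambda_Q$ has a smooth density $q$ on $e_0+\ii_N$, and $\E\|q\|_{C_b^k}\le C_{N,k}$ for all $k$.
\end{theorem}

We write $Y=\OO(\varepsilon)$ if $\|Y\|_{L^p}\le C_p\varepsilon$ for all $p$. An event holds \emph{with overwhelming probability} (w.o.p.) as $\tau\to0$ if its complement has probability at most $C_p\tau^p$ for all $p$. Both notions are uniform in any other parameter. An intersection of polynomially many such events holds w.o.p. If $Y=\OO(1)$ and $\kappa>0$, then $|Y|\le\tau^{-\kappa}$ w.o.p.

Put $\kappa=H/(20(1+\theta))$. For small $\tau$, cover $[0,1]$ by at most $2\tau^{-1/2}$ subintervals of length $\tau^{1/2}$, called windows. In each window place $m=\lceil\tau^{-\kappa}\rceil$ equally spaced intervals of length $\tau$, called cells. Assumption \ref{ind} applies to the cells of each window. For a cell $Q$, let $\zeta_Q=(1,\tau^{-H}Z_Q)\in\R^{1+d}$. The first lemma is a form of the H\"older roughness of \cite{HP}.

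\begin{lemma}\label{rough}
With overwhelming probability, for every window and every $v\in\R^{1+d}$, some cell $Q$ of the window satisfies $|v\cdot\zeta_Q|\ge\tau^\kappa|v|$.
\end{lemma}

\begin{proof}
Fix a window, its $\sigma$-field $\G$ and a unit vector $v$. Let $Y_j=(v\cdot\zeta_{Q_j})^2$. The matrix $\E[\zeta_{Q_j}\zeta_{Q_j}^T\mid\G]$ has entries $\OO(1)$ and determinant $\det\Sigma_j$, so its inverse is $\OO(1)$. Hence w.o.p., for all $j$,
\[
\E[Y_j\mid\G]\ge2\tau^{\kappa/4},\qquad\E[Y_j^2\mid\G]\le\tau^{-\kappa/4}.
\]
On this event the Paley--Zygmund inequality gives $\PP(Y_j>\tau^{\kappa/4}\mid\G)\ge\tau^{3\kappa/4}$. By conditional independence, the conditional probability that $Y_j\le\tau^{\kappa/4}$ for all $j$ is at most $\exp(-\tau^{-\kappa/4})$. So $\max_j|v\cdot\zeta_{Q_j}|\ge\tau^{\kappa/8}$ w.o.p. Apply this to all windows and to all $v$ in a $\tau^2$-net of the unit sphere. Since w.o.p.\ $|\zeta_Q|\le\tau^{-1}$ for all cells, the lemma follows.
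\end{proof}

The next two statements are the analogues of the small ball estimates in \cite[Section 3]{BOZ}.

\begin{lemma}\label{small}
Let $F_t=\sum_{|I|\le N}c_IZ^I_{0,t}$, with deterministic coefficients such that $\sum c_I^2=1$. Then $\|F\|_\infty^{-1}=\OO(1)$, uniformly in $c$.
\end{lemma}

\begin{proof}
We argue by induction on $N$. If $|c_\emptyset|\ge1/2$, which covers $N=0$, we use $F_0=c_\emptyset$. Otherwise put
\[
c^i=(c_{I*i})_I,\qquad\mu=\max_{0\le i\le d}\tau^{H_i}|c^i|,\qquad v^i_t=\mu^{-1}\tau^{H_i}\sum_Ic_{I*i}Z^I_{0,t}.
\]
Then $\mu\ge\tau/C$. A word of length at least two ending in $i$ has weight at least $H+H_i$. So, for a cell $Q=[s,s+\tau]$, the relation $\Z_{0,s+\tau}=\Z_{0,s}\Z_Q$ gives
\[
F_{s+\tau}-F_s=\mu\,(v_s\cdot\zeta_Q+r_Q),\qquad r_Q=\OO(\tau^H).
\]
The $H/2$-H\"older seminorm of $v$ is $\OO(1)$. One component of $v$ has a coefficient vector of norm one, so $\|v\|_\infty^{-1}=\OO(1)$ by induction. Thus w.o.p.\ $\|v\|_\infty\ge\tau^\kappa$, the seminorm of $v$ and all $|\zeta_Q|$ are at most $\tau^{-\kappa}$, and all $|r_Q|$ are at most $\tau^{H/2}$.

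Let $t_*$ maximize $|v|$. By Lemma \ref{rough}, w.o.p.\ a window containing $t_*$ has a cell $Q=[s,s+\tau]$ with $|v_{t_*}\cdot\zeta_Q|\ge\tau^{2\kappa}$. For this cell,
\[
|F_{s+\tau}-F_s|\ge\mu\big(\tau^{2\kappa}-\tau^{H/4-2\kappa}-\tau^{H/2}\big)\ge2\tau^2
\]
when $\tau$ is small, because $\kappa\le H/20$. Hence $\|F\|_\infty\ge\tau^2$ w.o.p.
\end{proof}

\begin{corollary}\label{gram}
We have $\lambda^{-1}=\OO(1)$, where
\[
\lambda=\inf_{\eta\in\ii_N^*,\,|\eta|=1}\ \sum_{i=1}^d\int_0^1\eta(\Ad_{\Z_{0,t}}e_i)^2\,dt .
\]
\end{corollary}

\begin{proof}
Fix a unit $\eta$. Then $\eta(\Ad_{\Z_{0,t}}e_i)=\sum_IZ^I_{0,t}\,\eta(\ad_{e_{i_1}}\cdots\ad_{e_{i_k}}e_i)$. The brackets on the right, for $i\ge1$, span $\ii_N$. So for some $i\ge1$ the coefficient vector has norm at least $1/C$. Call the corresponding function $F$, and let $h=\OO(1)$ be its $H/2$-H\"older seminorm. Then
\[
\int_0^1F^2dt\ge C^{-1}\|F\|_\infty^2\min\big(1,(\|F\|_\infty/h)^{2/H}\big).
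\]
By Lemma \ref{small}, the quadratic form defining $\lambda$ is at least $\tau$ at $\eta$, w.o.p. Its norm is at most $\tau^{-1}$ w.o.p. Using a $\tau^3$-net of the sphere we get $\lambda\ge\tau/2$ w.o.p.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourier}]
We may suppose that $\nu$ is an integer and $|\xi|$ is large. We use intervals contained in $Q$, so their $\sigma$-field $\G$ contains $\F_Q$, and it is enough to bound the conditional expectation given $\G$. By \eqref{scale} we may take $Q=[0,1]$. Write $\Lambda=\Lambda_Q$, extend $\xi$ by $\xi(e_0)=0$, and truncate all products at degree $N$. Define $m$, $\tau$ and the intervals by
\[
m=\big\lceil|\xi|^{1/(4+4\theta)}\big\rceil,\qquad|\xi|\tau^H=m^{-1/4},\qquad Q_j=[t_j,t_j+\tau],\quad t_j=\frac{j-1}m .
\]
Since $\tau\le\tau^H\le|\xi|^{-1}$, Assumption \ref{ind} applies to $Q_1,\dots,Q_m$. Also $m\tau^H\le Cm^{-3}$.

\emph{Step 1: expansion of the phase.} Write $\Z_{Q_j}=e^{u_j}e^{\tau e_0}$. The $u_j\in\ii_N$ are independent given $\G$, and
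\[
u_j=\sum_{i\ge1}Z^i_{Q_j}e_i+\OO(\tau^{2H}).
\]
Let $g_j$ be obtained from $\Z_{0,t_j}$ by replacing each $\Z_{Q_k}$, $k<j$, by $e^{\tau e_0}$, and let $g=g_{m+1}$. These elements are $\G$-measurable. With products ordered from left to right,
\[
g_j=\Big(\prod_{k<j}\exp(-\Ad_{\Z_{0,t_k}}u_k)\Big)\Z_{0,t_j},\qquad
\Z_{0,1}=\Big(\prod_{j\le m}\exp(\Ad_{g_j}u_j)\Big)g .
\]
The first identity and nilpotency give $g_j=\Z_{0,t_j}+\OO(m\tau^H)$. The second gives
\[
\xi(\Lambda)=\xi(\log g)+\sum_j\ell_j(u_j)+R,\qquad\ell_j(u)=\xi\big(T_{\log g}^{-1}\Ad_{g_j}u\big).
\]
Here $R$ is a polynomial in the coordinates of $u_1,\dots,u_m$, whose monomials have degrees between $2$ and $N$. Its coefficients are $\G$-measurable and $\OO(|\xi|)$, and there are at most $Cm^k$ monomials of degree $k$. The sum $R^*$ of the absolute values of the terms of $R$ therefore satisfies
\[
R^*=\OO(|\xi|m^2\tau^{2H})=\OO(|\xi|^{-1/2}).
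\]

\emph{Step 2: removal of $R$.} Let $\phi_j=\E[e^{i\ell_j(u_j)}\mid\G]$ and $\mathcal S=\sum_j(1-|\phi_j|^2)$. Replace $e^{iR}$ by $\sum_{k<2\nu}(iR)^k/k!$. The error is $\OO(|\xi|^{-\nu})$. Each monomial of $R^k$ involves at most $2\nu N$ of the $u_j$, and by conditional independence every other index contributes the factor $\phi_j$. Since $|\phi_j|\le\exp(-(1-|\phi_j|^2)/2)$, we obtain
\begin{equation}\label{remove}
\big|\E[e^{i\xi(\Lambda)}\mid\G]\big|\le e^{\nu N}e^{-\mathcal S/2}\sum_{k<2\nu}\E[(R^*)^k\mid\G]+\OO(|\xi|^{-\nu}).
\end{equation}

\emph{Step 3: lower bound on $\mathcal S$.} For a real random variable $Y$ with an independent copy $Y'$,
\[
1-|\E e^{iY}|^2=\E\big(1-\cos(Y-Y')\big)\ge\operatorname{Var}Y-\E Y^4 .
\]
Define $a_j\in\R^d$ by $a_j^i=\ell_j(e_i)/|\xi|$. It is $\G$-measurable and $\OO(1)$, and
\[
\ell_j(u_j)=m^{-1/4}\big(a_j\cdot\tau^{-H}Z_{Q_j}+\OO(\tau^H)\big).
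\]
Applying the inequality conditionally gives $1-|\phi_j|^2\ge m^{-1/2}a_j^T\Sigma_ja_j-\OO(m^{-1})$.

Let $\eta=|\xi|^{-1}\xi\circ T_\Lambda^{-1}\in\ii_N^*$. Both $|\eta|$ and $|\eta|^{-1}$ are $\OO(1)$. By Step 1, $a_j^i=\eta(\Ad_{\Z_{0,t_j}}e_i)+\OO(m^{-3})$. Comparing a Riemann sum with its integral,
\[
\frac1m\sum_j|a_j|^2\ge\lambda|\eta|^2-\OO(m^{-H}).
\]
By Corollary \ref{gram}, the left side is at least $m^{-H/10}$ w.o.p.\ as $1/m\to0$. By Assumption \ref{ind}, so is the smallest eigenvalue of every $\Sigma_j$. Hence w.o.p.
\[
\mathcal S\ge m^{1/2-H/5}-\OO(1),\qquad\text{and so}\qquad\mathcal S\ge m^{1/4}.
\]
Thus $\|e^{-\mathcal S/2}\|_{L^2}$ decays faster than any power of $|\xi|$, and the estimate follows from \eqref{remove}. The statement about $q$ follows by Fourier inversion for a regular conditional distribution.
\end{proof}

\section{Integration by parts formula}

Assume UFG on $\mathcal D$. Let $K\subset\mathcal D$ be at distance at least $\rho_0>0$ from the complement of $\mathcal D$, and let $K'$ be its $\rho_0/2$-neighborhood. When $\mathcal D=\R^n$ we may take $K=\R^n$. Fix a list of words $I_1,\dots,I_M\in\A_1$, with repetitions allowed, that contains every word of $\A_1(l)$. Put $E_j=e_{[I_j]}$, $W_j=V_{[I_j]}$, and
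\[
\pi_a=e^{a_MW_M}\circ\dots\circ e^{a_1W_1}\quad(a\in\R^M),\qquad\Psi_A=e^{V_A}\quad(A\in\g_N),
\]
where $e^Y$ is the time-one flow of $Y$ and $N\ge\max|I_j|$. We write $Y^\psi=(D\psi)^{-1}\,Y\circ\psi$ for the pullback of $Y$ by $\psi$, and $\B_r$ for the centered ball of radius $r$.

Constants now depend only on the list, on $l$, $\rho_0$, the dimensions, upper bounds on the $C^k_b$ norms of the $V_i$ and $\omega_I^J$, the constants of the noise, and $N$ where it appears. A smooth function is \emph{admissible} if it and each of its derivatives are bounded by such constants. We work with $|a|\le4r$ and $|A|\le r_N$, where $r$ and $r_N$ are small and \emph{$r$ does not depend on $N$}. Since the vector fields are bounded, all the trajectories below that start in $K'$ stay in $\mathcal D$.

The first lemma is the deterministic form of a computation in \cite{Ku,BOZ}.

\begin{lemma}\label{frame}
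There are admissible $M\times M$ matrices $\beta(A,z)$, $\beta'(a,z)$, $\beta''(a,z)$, equal to the identity at $A=0$ or $a=0$ and with admissible inverses, such that
\begin{gather*}
W_j(\Psi_Az)=D\Psi_A(z)\sum_k\beta_{jk}W_k(z),\\
W_j(\pi_az)=D\pi_a(z)\sum_k\beta'_{jk}W_k(z),\qquad
\partial_{a_j}\pi_az=D\pi_a(z)\sum_k\beta''_{jk}W_k(z),
\end{gather*}
as long as the trajectories involved stay in $\mathcal D$.
\end{lemma}

\begin{proof}
By UFG, $[V_A,W_j]=\sum_kc_{jk}(A,\cdot)W_k$ on $\mathcal D$, with $c$ admissible and linear in $A$. The vectors $y_j(u)=W_j^{\Psi_{uA}}(z)$ therefore solve $\dot y_j=\sum_kc_{jk}(A,\Psi_{uA}z)y_k$. Let $\beta$ be the fundamental solution of this system at time one. Applying this to each factor of $\pi_a$ gives $\beta'$. It also gives $\beta''$, because $(D\pi_a)^{-1}\partial_{a_j}\pi_a$ is the pullback of $W_j$ by $e^{a_jW_j}\circ\dots\circ e^{a_1W_1}$. The inverses are admissible once $r$ and $r_N$ are small.
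\end{proof}

Give degree $b$ to the coordinates of the part of $A$ of degree $b$. Let $\mathcal E_k$ be the class of vector fields $\sum_j\epsilon_j(A,z)W_j(z)$ in which each $\epsilon_j$ is a finite sum of admissible functions multiplied by monomials in $A$ of degree at least $k$.

\begin{lemma}\label{intertwine}
With $R$ and $L$ acting on the variable $A$, we have for $1\le j\le M$ and $0\le i\le d$
\[
R_{E_j}\Psi_A(z)\in D\Psi_A(z)\big(W_j(z)+\mathcal E_1\big),\qquad
V_i(\Psi_Az)-L_{e_i}\Psi_A(z)\in D\Psi_A(z)\,\mathcal E_N .
\]
\end{lemma}

\begin{proof}
Let $E$ be a homogeneous Lie polynomial of degree $b\le N$. With untruncated brackets, Taylor's formula reads
\[
V_E^{\Psi_{uA}}=\sum_{k<N}\frac{u^k}{k!}V_{\ad_A^kE}+\int_0^u\frac{(u-s)^{N-1}}{(N-1)!}V_{\ad_A^NE}^{\Psi_{sA}}\,ds .
\]
The terms of degree at most $N$ add up to $V_{e^{u\ad_A}E}$, computed in $\g_N$. Each other term is a bracket of some degree $b'>N$, or its pullback, multiplied by a monomial in $A$ of degree $b'-b$. By UFG and Lemma \ref{frame}, uniformly in $u\in[0,1]$,
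\begin{equation}\label{pull}
V_E^{\Psi_{uA}}\in V_{e^{u\ad_A}E}+\mathcal E_{N+1-b}.
\end{equation}
The variation of constants formula then gives
\begin{equation}\label{duhamel}
(D\Psi_A)^{-1}\partial_\epsilon\Psi_{A+\epsilon E}\big|_{\epsilon=0}=\int_0^1V_E^{\Psi_{uA}}du\in V_{T_AE}+\mathcal E_{N+1-b}.
\end{equation}
If $E'$ is homogeneous of degree $b'$, the parts of degree $b$ of $R_{E'}(A)$ and $L_{E'}(A)$ are homogeneous polynomials of degree $b-b'$ in $A$. Applying \eqref{duhamel} to each part, we get
\[
(D\Psi_A)^{-1}R_{E'}\Psi_A\in V_{E'}+\mathcal E_{N+1-b'},\qquad
(D\Psi_A)^{-1}L_{E'}\Psi_A\in V_{e^{\ad_A}E'}+\mathcal E_{N+1-b'}.
\]
The first claim is the case $E'=E_j$. For the second, take $E'=e_i$ and compare with \eqref{pull} at $u=1$.
\end{proof}

We can now express the difference between the flow and its approximation as a change of the parameter $a$.

\begin{lemma}\label{compare}
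There is $\rho_N>0$ such that the following holds if $[\Z]_Q\le\rho\le\rho_N$ and $z\in K'$. There are maps $b,b':\B_{3r}\to\B_{4r}$, within $C\rho^N$ of the identity in $C^1$, such that
\[
\Phi_Q(\pi_az)=\Psi_{\Lambda_Q}(\pi_{b(a)}z),\qquad\pi_a(\Phi_Qz)=\pi_{b'(a)}(\Psi_{\Lambda_Q}z).
\]
\end{lemma}

\begin{proof}
Let $\Pi(A,a)=\Psi_A(\pi_az)$. By Lemmas \ref{frame} and \ref{intertwine},
\[
V_i(\Pi)=L_{e_i}\Pi+\sum_k\epsilon_{ik}(A,a)\,\partial_{a_k}\Pi,
\]
where the $\epsilon_{ik}$ are sums of admissible functions times monomials in $A$ of degree at least $N$. Solve on $Q$ the system
\[
dA=\sum_iL_{e_i}(A)\,dZ^i,\qquad db=\sum_i\epsilon_i(A,b)\,dZ^i,
\]
starting from $(0,a)$. As long as the solution stays in the domain of $\Pi$, its image under $\Pi$ solves \eqref{sde} from $\pi_az$. The final value of $A$ is $\Lambda_Q$.

Let $d_\rho$ multiply terms of degree $k$ by $\rho^k$, and write $\Z=d_\rho\Z'$, $A=d_\rho A'$. Then $[\Z']_Q\le1$, the path $A'$ stays in a fixed bounded set, and $db=\sum_i\rho\,\epsilon_i(d_\rho A',b)\,dZ'^i$. These coefficients are $O(\rho^N)$ in every $C^k$ norm. The same is true, on bounded sets, of the coefficients of the linear equation for $\partial_ab$. After a cutoff, Lipschitz dependence on the vector fields gives $|b-a|+|\partial_ab-\mathrm{Id}|\le C\rho^N$ throughout $Q$. For small $\rho$ the cutoff is never reached, and the first identity follows.

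For the second, the curve $y_u=\Psi_{\Lambda_Q}(\pi_{(1-u)b(0)}z)$, $u\in[0,1]$, joins $\Phi_Qz$ to $\Psi_{\Lambda_Q}z$. By Lemma \ref{frame}, $\dot y_u=\sum_j\lambda_j(u)W_j(y_u)$ with $|\lambda_j|\le C\rho^N$. Solve
\[
\dot a^k_u=-\sum_j\lambda_j(u)\,(\beta''^{-1})_{jk}(a_u,y_u),\qquad a_0=a .
\]
By Lemma \ref{frame} again, $\pi_{a_u}(y_u)$ is constant. The map $b'(a)=a_1$ has the required properties.
\end{proof}

Let $f$ be smooth with $|f|\le1$. We consider two cases:
\begin{equation}\label{cases}
\begin{aligned}
&\text{(i)}&U(a)&=\E f(\Phi_{0,1}\pi_ax),&&x\in K;\\
&\text{(ii)}&U(a)&=\E f(\pi_a\Phi_{0,1}x),&&x\in\R^n,\ \operatorname{supp}f\subset K .
\end{aligned}
\end{equation}
Put $c_*=2+\max_j\|I_j\|$. This number does not depend on $N$.

\begin{proposition}\label{ibp}
In both cases, for every $N$ and all $\delta\le\delta_N$, there is a smooth function $U_\delta$ on $\B_{3r}$ such that
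\begin{align}
|\partial^\alpha U_\delta|&\le C_{N,\alpha}\,\delta^{-c_*|\alpha|}&&\text{for all }\alpha,\label{cost}\\
\Big|\int(U-U_\delta)\varphi\,da\Big|&\le C_N\,\delta^{NH/2}\|\varphi\|_{C^1}&&\text{for all }\varphi\in C_c^1(\B_{2r}).\label{error}
\end{align}
The constants do not depend on $f$ or $x$.
\end{proposition}

\begin{proof}
In case (i) let $Q=[0,\delta]$ and $G(A,a)=f(\Phi_{\delta,1}\Psi_A\pi_ax)$. In case (ii) let $Q=[1-\delta,1]$ and $G(A,a)=f(\pi_a\Psi_Az)$, where $z=\Phi_{0,1-\delta}x$. In both cases $G$ is smooth, $\F_Q$-measurable and bounded by one. Moreover
\begin{equation}\label{trade}
\partial_{a_j}G=\sum_k\Gamma_{jk}(A,a)\,R_{E_k}G,
\end{equation}
with $\Gamma$ admissible and $\F_Q$-measurable. Indeed, by Lemma \ref{frame}, $\partial_{a_j}\Psi_A\pi_ax$ is an admissible combination of the vectors $D\Psi_AW_k$ at $\pi_ax$. Likewise $\partial_{a_j}\pi_a\Psi_Az$ is the image under $D\pi_a$ of such a combination at $z$. By Lemma \ref{intertwine}, for small $r_N$, the $D\Psi_AW_k$ are admissible combinations of the $R_{E_j}\Psi_A$. In case (ii) this argument needs $z\in K'$. If $z\notin K'$, then $G$ vanishes on the domain considered and we take $\Gamma=0$.

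Let $\sigma=\min(H/2,1/N,1/\dim\g_N)$. Let $\chi$ be a smooth cutoff on $\g_N$, equal to one on $\B_1$ and supported in $\B_2$. With $q$ as in Theorem \ref{fourier} and $\hat G(A,a)=G(\Delta_\delta A,a)$, define
\[
U_\delta(a)=\E\big[\chi(\delta^\sigma\hat\Lambda_Q)G(\Lambda_Q,a)\big]=\E\int_{e_0+\ii_N}\hat G(A,a)\,\chi(\delta^\sigma A)\,q(A)\,dA .
\]
On the support of the cutoff, $|\Delta_\delta A|\le2\delta^{H/2}\le r_N$. By \eqref{trade}, $\partial_{a_j}\hat G=Y_j\hat G$ there, with
\[
Y_j=\sum_k\delta^{-\|I_k\|}\,\Gamma_{jk}(\Delta_\delta A,a)\,R_{E_k}.
\]
This vector field is tangent to $e_0+\ii_N$. For any smooth $w(A,a)$ carried by the support of the cutoff, we get the integration by parts formula
\[
\partial_{a_j}\int\hat G\,w\,dA=\int\hat G\,\big(\partial_{a_j}w-\operatorname{div}(wY_j)\big)\,dA .
\]
Since $\sigma N\le1$, the coefficients of $Y_j$ and their derivatives are at most $C\delta^{1-c_*}$ on this support. Its volume is at most $C\delta^{-1}$. Iterating the formula, the derivative $\partial^\alpha_a$ of the integral is bounded by $C\delta^{-c_*|\alpha|}\|q\|_{C_b^{|\alpha|}}$ for $|\alpha|\ge1$. This bound is integrable by Theorem \ref{fourier}, so we may differentiate under the expectation. This proves \eqref{cost}.

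Because $\gamma>H/2$, the event
\[
\Omega_\delta=\big\{|\hat\Lambda_Q|\le\delta^{-\sigma},\ [\Z]_Q\le\delta^{H/2}\big\}
\]
holds w.o.p.\ as $\delta\to0$. On $\Omega_\delta$ the cutoff equals one. By Lemma \ref{compare}, the random variable whose mean is $U(a)$ equals $G(\Lambda_Q,b(a))$ there, for a map $b$ within $C\delta^{NH/2}$ of the identity in $C^1$. (In case (ii) with $z\notin K'$, both sides vanish.) For small $\delta$, $b$ is a diffeomorphism from $\B_{3r}$ onto a set containing $\B_{2r}$. Changing variables in the second integral,
\begin{align*}
&\Big|\int G(\Lambda_Q,b(a))\varphi(a)\,da-\int G(\Lambda_Q,a)\varphi(a)\,da\Big|\\
&\qquad\le\int_{\B_{3r}}\big|\varphi(a)-\varphi(b(a))\det Db(a)\big|\,da\le C\delta^{NH/2}\|\varphi\|_{C^1}.
\end{align*}
The complement of $\Omega_\delta$ contributes less than any power of $\delta$, and \eqref{error} follows.
\end{proof}

\section{Regularization bounds}

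\begin{proposition}\label{smooth}
In both cases of \eqref{cases}, $U$ is smooth on $\B_r$ and $|\partial^\alpha U|\le C_\alpha$, uniformly in $f$ and $x$. In case (i) this remains true for Borel $f$ with $|f|\le1$.
\end{proposition}

\begin{proof}
Let $\psi\in C_c^\infty(\B_{2r})$ equal one on $\B_r$. Apply \eqref{error} to $\varphi(a)=\psi(a)e^{-i\xi\cdot a}$, and use \eqref{cost} to integrate by parts $j$ times. For $|\xi|\ge1$ this gives
\[
|\widehat{\psi U}(\xi)|\le C_N\delta^{NH/2}|\xi|+C_{N,j}(\delta^{c_*}|\xi|)^{-j}.
\]
For large $|\xi|$ choose $\delta=|\xi|^{-1/(2c_*)}$. The right side becomes $C|\xi|^{1-NH/(4c_*)}+C|\xi|^{-j/2}$. Since $N$ and $j$ are arbitrary and $U$ is continuous, the first claim follows. In case (i), the class of $f:\R^n\to[-1,1]$ for which the bounds hold is closed under pointwise limits, by dominated convergence and the Arzel\`a--Ascoli theorem. Hence it contains all Borel functions with values in $[-1,1]$.
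\end{proof}

For a function $u$ and vector fields $Y_1,\dots,Y_k$ we set
\[
Y_1\cdots Y_ku(x)=\partial_{s_1}\cdots\partial_{s_k}u(e^{s_kY_k}\cdots e^{s_1Y_1}x)\big|_{s=0},
\]
which is the usual derivative if $u$ is smooth. Theorem \ref{main} is contained in the case $\mathcal D=K=\R^n$ of the next result.

\begin{theorem}\label{local}
Assume UFG on $\mathcal D$, and let $K$ be as in Section 4. Let $k,k',\nu\ge0$ and $I_1,\dots,I_k$, $J_1,\dots,J_{k'}\in\A_1$. There is $C$ such that
\[
\big|V_{[I_1]}\cdots V_{[I_k]}P_t\big(V_{[J_1]}\cdots V_{[J_{k'}]}f\big)(x)\big|\le\frac{Ct^{-\sum\|I_j\|-\sum\|J_j\|}\,\|f\|_\infty}{\big(1+t^{-H}\operatorname{dist}(x,\operatorname{supp}f)\big)^{\nu}}
\]
for $t\in(0,1]$, $f\in C_b^\infty$ and $x\in\R^n$, provided that $x\in K$ if $k\ge1$, and $\operatorname{supp}f\subset K$ if $k'\ge1$.
\end{theorem}

\begin{proof}
We rescale as in \cite{BOZ}. The map $\Phi_{0,t}$ is the time-one flow of the vector fields $t^{H_i}V_i$, driven by the path \eqref{scale} with $s=0$ and $\tau=t$. The brackets of these fields are $t^{\|I\|}V_{[I]}$. They satisfy UFG with the coefficients $\delta_I^J$ if $\|I\|\le l$, and $t^{\|I\|-\|J\|}\omega_I^J$ otherwise. All the constants of Section 4 are therefore uniform in $t\le1$. From now on $W_j$ and $\pi_a$ refer to the rescaled fields, for a list that begins with $I_1,\dots,I_k,J_1,\dots,J_{k'}$.

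Suppose that $|f|\le1$ and $k,k'\ge1$, and let
\[
\mathcal U(a,a')=\E f(\pi_{a'}\Phi_{0,t}\pi_ax),\qquad a,a'\in\B_r .
\]
If $k$ or $k'$ is zero, omit the corresponding variable. Case (i) of Proposition \ref{smooth}, applied to $f\circ\pi_{a'}$, bounds all derivatives in $a$. Case (ii), with starting point $\pi_ax$, bounds all derivatives in $a'$. After a cutoff, the Fourier transform of $\mathcal U$ decays rapidly in each of the two groups of variables, and hence jointly. So $\mathcal U$ is smooth on $\B_{r/2}\times\B_{r/2}$, with uniformly bounded derivatives. The quantity to be estimated, multiplied by $t^{\sum\|I_j\|+\sum\|J_j\|}$, is the absolute value of
\[
\partial_{a_1}\cdots\partial_{a_k}\partial_{a'_{k+1}}\cdots\partial_{a'_{k+k'}}\mathcal U(0,0).
\]
This proves the case $\nu=0$.

The rescaled fields have $C_b^j$ norms at most $C_jt^H$. Hence $|\pi_az-z|\le Ct^H$ and $\Phi_{0,t}z-z=\OO(t^H)$, uniformly in $z$. Markov's inequality gives
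\[
\|\mathcal U\|_\infty\le C\big(1+t^{-H}\operatorname{dist}(x,\operatorname{supp}f)\big)^{-2\nu}.
\]
We conclude by the interpolation inequality $|\partial^\alpha\mathcal U(0,0)|\le C\|\mathcal U\|_\infty^{1/2}\|\mathcal U\|_{C^{2|\alpha|}}^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hor}]
We keep the rescaled fields $W_j$, and write $W^\alpha$ for a product of them.

(1) UFG holds near any $x\in\mathcal H$, and $a\mapsto\pi_ax$ is a submersion at $0$. Proposition \ref{smooth} then shows that $P_tf$ is smooth near $x$. If $S$ is a Borel set of measure zero, so is $\Phi_{0,t}^{-1}(S)$, and Fubini's theorem gives $P_t1_S=0$ almost everywhere. By continuity, $P_t1_S(x)=0$.

(2) Let $K\subset\mathcal H$ be compact. Near $K$, the coordinate vector fields are smooth combinations of the $W_j$. So for $f$ supported in $K$, any derivative $\partial^\beta f$ is a finite sum of terms $W^\alpha(c_\alpha f)$ with $c_\alpha$ smooth. For fixed $t$, Theorem \ref{local} gives
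\[
|\partial_x^{\beta'}P_t(\partial^\beta f)(x)|\le C\|f\|_\infty,
\]
for $x\in K$, and for all $x$ if $\beta'=0$. Take $f(y)=\psi(y)e^{i\xi\cdot y}$ with $\psi$ a cutoff. It follows that the Fourier transform of $\psi(y)\PP(X_t^x\in dy)$ decays rapidly, and so do its derivatives in $x\in K$. Fourier inversion proves the claim.

(3) Fix $x$ and $y$. Let $u$ be the derivative of $p_t(x,\cdot)$ in the statement, taken with the rescaled fields. Let $D$ be the ball of center $y$ and radius $t^H$. The adjoint of a rescaled bracket $Y$ is $-Y-\operatorname{div}Y$, and $\operatorname{div}Y$ is admissible. By duality, Theorem \ref{local} with $f\in C_c^\infty(D)$ yields
\begin{equation}\label{L1}
\int_D|W^\alpha u|\le C_\alpha\big(1+t^{-H}|x-y|\big)^{-\nu}.
\end{equation}

To pass to a pointwise bound we use a scaling map of the kind introduced in \cite{NSW}; see also \cite{St}. Take for the list the set $\A_1(l)$, ordered so that the matrix $\mathsf W=(W_1,\dots,W_n)(y)$ has $|\det\mathsf W|=v_t(y)$. By maximality and Cramer's rule, each $W_k(y)$ is a combination of the columns of $\mathsf W$ with coefficients in $[-1,1]$. Let $\varpi(a)=\pi_{(a,0)}y$ for $a\in\R^n$. By Lemma \ref{frame}, both $D\varpi(a)$ and $(W_1,\dots,W_n)(\varpi(a))$ have the form
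\[
D\pi_{(a,0)}(y)\,\mathsf W\,(\mathrm{Id}+\epsilon(a)),
\]
with $\epsilon$ admissible and $\epsilon(0)=0$. So, on a ball whose radius is uniform in $t$ and $y$, we have $|\det D\varpi|\ge v_t(y)/2$. On this ball the pullbacks $\tilde W_1,\dots,\tilde W_n$ of $W_1,\dots,W_n$ form an admissible frame, which is the coordinate frame at $0$.

The map $\varpi$ is injective on a smaller ball $\B_{r'}$, also of uniform radius. Indeed, if $a,\tilde a\in\B_{r'}$, the inverse function theorem gives $\tilde a=e^{w\cdot\tilde W}a$ with $|w|\le Cr'$. Suppose that $\varpi(a)=\varpi(\tilde a)=z$. Then $e^Yz=z$ for $Y=\sum_{j\le n}w_jW_j$. The Lipschitz constant of $Y$ is at most $Cr'$, so $|e^Yz-z-Y(z)|\le|Y(z)|/2$ if $r'$ is small. This forces $Y(z)=0$, and hence $w=0$.

We may also assume that $\varpi(\B_{r'})\subset D$. The embedding $W^{n,1}\subset L^\infty$ and a change of variables give
\[
|u(y)|\le C\sum_{|\alpha|\le n}\int_{\B_{r'}}|(W^\alpha u)\circ\varpi|\,da\le\frac C{v_t(y)}\sum_{|\alpha|\le n}\int_D|W^\alpha u| .
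\]
Together with \eqref{L1}, this completes the proof.
\end{proof}

\section{Examples}

\subsection{Fractional Brownian motion}

Let $Z$ be a fractional Brownian motion with $H>1/4$, lifted as the limit of its piecewise linear approximations \cite{CQ}. Its iterated integrals have all moments, and Assumption \ref{mom} follows from self-similarity and stationarity of the increments.

Take $\theta=2$ and $\varphi\in C_c^\infty(0,1)$ with integral one. For $Q_j=[t_j,t_j+\tau]$ put
\[
h_j(t)=\tau^{H-1}\int_0^t\varphi\big((s-t_j)/\tau\big)\,ds .
\]
In the Cameron--Martin space of the scalar process on $\R$,
\[
\langle h_j,h_k\rangle=c\int|\hat\varphi(\omega)|^2|\omega|^{2H-1}e^{i\omega(t_j-t_k)/\tau}d\omega=O\big((1+|t_j-t_k|/\tau)^{-2H}\big).
\]
Since $m\cdot m^{-4H}\le1$, the Gram matrix of the $h_j$ has norm at most a constant $C_0$. The covariance of $Z$ therefore dominates $C_0^{-1}\sum_jh_j\otimes h_j$ in each component. On an enlarged space we can write
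\[
Z=Z'+C_0^{-1/2}\sum_j\lambda_jh_j,
\]
where the $\lambda_j$ are independent standard Gaussian vectors, independent of $Z'$. The lift over an interval is a function of the increments in that interval. So Assumption \ref{ind} holds with $\G=\sigma(Z')$ and $\Sigma_j=C_0^{-1}\mathrm{Id}$.

\subsection{Local functionals of independent variables}

Now let $H>1/2$, and define the iterated integrals in the sense of Young. Then Assumption \ref{mom} reduces to
\begin{equation}\label{first}
\|Z_{s,t}\|_{L^p}\le C_p|t-s|^H .
\end{equation}
To see this for $|I|\ge2$, note that $Z^I_Q$ is the sum of the products $Z^{I'}_{S_-}Z^{I''}_{S_+}$. Here $S$ runs over the dyadic subintervals of $Q$, with halves $S_\pm$, and $I=I'*I''$ over the splittings into nonempty words. By induction and H\"older's inequality, generation $k$ contributes $\OO(2^k(2^{-k}|Q|)^{\|I\|})$, and $\|I\|>1$.

Consider independent variables, or an independently scattered random measure, indexed by intervals $S$ of $\R$. We identify $S$ with its center $x$ and length $y$. Suppose that $Z_{s,t}$ depends only on the noise attached to the intervals that meet $(s,t)$. Let $\G$ be generated by the noise attached to the intervals contained in no $Q_j$. Then conditions 1 and 2 of Assumption \ref{ind} hold. It remains to check \eqref{first} and condition 3 for an interval $Q$ of length $\tau$. Independent copies of the processes below give noises of higher dimension.

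\begin{example}[Coin tosses]
For the process \eqref{coins}, Khintchine's inequality gives
\[
\|Z_Q\|_{L^p}^2\le C\sum_{2^{-k}\ge\tau}\tau^22^{k(2-2H)}+C\sum_{2^{-k}<\tau}\tau2^{k(1-2H)}\le C\tau^{2H}.
\]
Since $Q$ contains a dyadic interval of length at least $\tau/4$, we have $\Sigma\ge4^{-2H}\mathrm{Id}$.
\end{example}

\begin{example}[Fractional Poisson motion \cite{Ga}]
Let $Z_t=\int|S\cap[0,t]|\,\tilde N(dS)$, where $\tilde N$ is a compensated Poisson measure of intensity $y^{2H-4}dx\,dy$. For $p\ge2$, the $p$th cumulant of $Z_Q$ is $c_p\tau^{p+2H-2}\le c_p\tau^{pH}$, which gives \eqref{first}. The conditional variance is $\int_0^\tau(\tau-y)y^{2H-2}dy=c\tau^{2H}$.
\end{example}

In the last two examples, $\mathcal W$ is a white noise on $\{y>0\}$, and $k\ge0$ is smooth, supported in $(-1/2,1/2)$, with $\int k^2=1$.

\begin{example}[Imaginary multiplicative chaos \cite{JSW}]
Let $0<\beta<1$, $H=1-\beta^2/2$, and
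\[
\phi_j(u)=\int_{2^{-j}<y<1}y^{-1}k\Big(\frac{u-x}y\Big)\,\mathcal W(dx,dy),\qquad
Z^{(j)}_t=2^{j\beta^2/2}\int_0^te^{i\beta\phi_j(u)}du\in\mathbb C=\R^2 .
\]
If $2^{-j}\le\tau$, then $Z_Q^{(j+1)}-Z_Q^{(j)}$ is a sum of $O(2^j\tau)$ terms bounded by $C2^{-jH}$. Given the noise on $\{y>2^{-j}\}$, these terms are centered and have a bounded range of dependence. So the sum is $\OO((2^j\tau)^{1/2}2^{-jH})$. For the first such $j$ we also have $|Z_Q^{(j)}|\le C\tau^H$. Hence $Z=\lim Z^{(j)}$ exists and satisfies \eqref{first}.

Let $\psi$ be the part of the field due to the intervals $S\not\subset Q$. On the middle half of $Q$ only lengths $y\ge\tau/4$ contribute. There $\psi$ is smooth, $\operatorname{Var}\psi\ge\log(1/\tau)$, and $\operatorname{Var}\psi^{(j)}\le C\tau^{-2j}$ for $j=1,2$. Thus $\mu=\tau\sup|\psi'|$, with the supremum over this half, is $\G$-measurable and $\OO(1)$.

Let $u_0$ be the center of $Q$, let $\rho=1/(20+20\mu)$, and let $h$ be the $L^2$-normalized indicator of $\{|x-u_0|\le\rho\tau/2,\ \rho\tau\le y\le2\rho\tau\}$. Given $\G$, the variable $\mathcal W(h)$ is standard Gaussian. Its covariance $\varphi(u)$ with the field is nonnegative, vanishes for $|u-u_0|>2\rho\tau$, and satisfies $\int\varphi^j=c_j\rho\tau$. For the Hermite polynomials $\mathrm{He}_1,\mathrm{He}_2$,
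\[
\E\big[Z_Q\,\mathrm{He}_j(\mathcal W(h))\mid\G\big]=(i\beta)^j\int\varphi(u)^j\,e^{i\beta\psi(u)+\beta^2\operatorname{Var}\psi(u)/2}\,du .
\]
On the support of $\varphi$, $|\psi-\psi(u_0)|\le1/10$. So these two complex numbers have modulus at least $c\rho\tau^H$, and the angle between them is within $1/5$ of $\pi/2$. Bessel's inequality gives $\Sigma\ge c\rho^2\,\mathrm{Id}$, which is condition 3.
\end{example}

\begin{example}[Hermite processes]
Let $q\ge1$ and $\alpha=(2-2H)/q$. The generalized field
\[
\phi(u)=\int y^{-1-\alpha/2}k\Big(\frac{u-x}y\Big)\,\mathcal W(dx,dy)
\]
has covariance $c|u-v|^{-\alpha}$. Its integrated Wick power $Z_t=\int_0^t{:}\phi(u)^q{:}\,du$ is a multiple of the Hermite process of order $q$. Scaling and hypercontractivity give \eqref{first}. Given $\G$, the component of order $q$ of $Z_Q$ is the multiple integral of its kernel restricted to $\{S\subset Q\}^q$. This kernel is deterministic and nonzero, so by scaling the conditional variance is at least $c\tau^{2H}$.

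For $q\ge3$, $|Z_t|$ has no exponential moment \cite[Chapter 6]{Ja}. The vector fields $V_1=\pm\sin x\,\partial_x$ satisfy UFG, and the Jacobian of their flow at $0$ is $e^{\pm Z_t}$. Theorem \ref{main} thus applies to equations whose Jacobian has no finite moment of positive order.
\end{example}

\end{document}
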